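\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[totalwidth=14cm,top=1.25in,bottom=1.25in,hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\cHit}{\overline{\mathrm{Hit}}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}

\begin{document}

\title[The length spectrum compactification is a ball]{The length spectrum compactification of a Hitchin component is a closed ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every split real simple Lie group, including $G_2'$, we prove that Parreau's compactification of the Hitchin component of a closed surface is homeomorphic to a closed ball.
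\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a closed oriented surface of genus at least two, let $\Gamma=\pi_1S$, and let $G$ be a split real simple adjoint Lie group with Cartan subspace $\fa$. The Hitchin component $\Hit(S,G)$ is a cell of dimension $N=|\chi(S)|\dim G$ \cite{Hit92}, which in rank one is Teichm\"uller space. The role of hyperbolic length is played by the function $\ell_\rho:\Gamma\to\fa$ that sends $\delta$ to the Jordan projection of $\rho(\delta)$. For $\PSL_n\R$, this is the ordered list of logarithms of the moduli of the eigenvalues.

Thurston compactified Teichm\"uller space by projective limits of length functions, and proved that the result is a closed ball \cite{FLP79}. Parreau \cite{Par12} extended the construction to higher rank. Her \emph{length spectrum compactification} $\cHit(S,G)$, also called the Weyl chamber length compactification, is the closure of the graph of $\rho\mapsto[\ell_\rho]$ in the product of the one-point compactification of $\Hit(S,G)$ with $\mathbb{P}(\fa^\Gamma)$. The mapping class group acts on it, and its boundary points are length functions of actions on affine buildings. The problem of determining its topology is raised by Burger--Iozzi--Parreau--Pozzetti in \cite{BIPP22}, where the boundary is shown to be a sphere for products of copies of $\PSL_2\R$. See also \cite{MOT24}.

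Much is known about individual boundary points. They have been studied through geodesic currents \cite{BIPP21,Rei25} and through the real spectrum \cite{BIPP23}, and in rank two they have been computed along rays of differentials \cite{LTW22,Rei26,Ma26}. There are also other compactifications whose boundaries are completely understood. Ouyang--Tamburelli \cite{OT21,OT23}, and for $G_2'$ Evans--Ouyang--Tamburelli \cite{EOT26}, replace $\ell_\rho$ by the length spectrum of the metric on an equivariant surface and find a boundary of mixed structures. This method is confined to rank two. For surfaces with punctures, Fock--Goncharov \cite{FG06,FG11} and Le \cite{Le16} attach a sphere of tropical points, or higher laminations, and Le proposes an extension to closed surfaces.

Here we return to the lengths of the representation itself, and extend Thurston's theorem to all ranks.

\begin{bigthm}\label{A}
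For every split real simple adjoint group $G$, the compactification $\cHit(S,G)$ is homeomorphic to a closed $N$-ball with interior $\Hit(S,G)$. In particular, its boundary is a sphere of dimension $N-1$.
\end{bigthm}

Tropical coordinates only exhibit the boundary as a quotient of a sphere, and the identifications are not an artifact of the coordinates. For $\PSL_3\R$, for example, twisting along a separating curve in two dominant directions exchanged by the opposition involution leads to the same limiting lengths. The main work is therefore to understand the set of all degenerations with a given length function. We show that it is convex in a suitable sense.

\begin{bigthm}\label{B}
For each nonseparating simple closed curve $\gamma$ there are a homeomorphism $\tau\mapsto\rho_\tau$ from $\R^N$ to $\Hit(S,G)$ and a map $L:\R^N\to\fa^\Gamma$, with homogeneous piecewise linear components and $L^{-1}(0)=\{0\}$, such that $\ell_{\rho_\tau}(\delta)-L(\tau)(\delta)$ is bounded for each $\delta\in\Gamma$. For every boundary point $[\ell_0]$, one can choose $\gamma$ so that $L^{-1}(\ell_0)$ is homeomorphic to a compact convex set.
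\end{bigthm}

Theorem \ref{A} then follows from Edwards' cell-like approximation theorem, so the homeomorphism we obtain is not explicit.

Several ingredients are adapted from earlier work. The coordinates are a variant of those of Fock--Goncharov \cite{FG06} and Bonahon--Dreyer \cite{BD14}; convexity of length functions in such coordinates is studied by Gupta \cite{Gup26}. Lemma \ref{pairing} follows Otal's method of recovering cross ratios from lengths \cite{Ota92}. The first half of Lemma \ref{crossing} is due to Reid for $\PSL_n\R$ \cite[Theorem 1]{Rei25}. The functions $m_i$ below are the potentials of Goncharov--Shen \cite{GS15}, and their change of base point is a form of the Pitman transform of \cite{BBO05}.

\section{Background material}

Throughout, the constant $C$ and the constants implicit in $O(\cdot)$ depend only on $G$.

\subsection{Total Positivity}
We take $G$ to be the group of real points of a split adjoint simple group of rank $r$. Fix Chevalley generators $\mathsf e_i,\mathsf f_i$, Borel subgroups $B^\pm=M\exp(\fa)U^\pm$, simple roots $\alpha_i$ and fundamental weights $\omega_i$, and put $\varrho=\sum_i\omega_i$. Let $w_0$ be the longest element of the Weyl group, $H^*=-w_0H$, and $\alpha_{i^*}(H)=\alpha_i(H^*)$. We write $H\le H'$ if $\omega_k(H)\le\omega_k(H')$ for all $k$.

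An \emph{upper word} is a finite product of \emph{letters} $\exp(e^p\mathsf e_i)$. We call $i$ the \emph{type} and $p\in\R$ the \emph{parameter} of the letter. \emph{Lower words} are defined with $\mathsf f_i$. For a word $x$, let $m_i(x)=\log\sum e^p$, the sum being over the letters of type $i$. We use the following facts from \cite{Lus94,BZ97,FZ99}, which also hold for Levi subgroups.

\begin{enumerate}[label=(P\arabic*),itemsep=1ex]
\item The words containing a reduced expression for $w_0$ form semigroups $U^\pm_{>0}$. Each of their elements is a unique word along any given reduced expression, and the formulas for rewriting it are subtraction-free in the quantities $e^p$.
\item For each $k$ there is a finite-dimensional module $V_k$ of the Lie algebra, with a weight basis in which all $\mathsf e_i,\mathsf f_i$ have nonnegative matrices. Its highest weight $\omega_k$ and its lowest weight $w_0\omega_k$ are simple; we index the corresponding basis vectors by $\top$ and $\bot$. (If $G$ is not simply laced, $V_k$ is obtained by folding and may be reducible.)
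\item The quantities $e^p$ of a reduced word $x\in U^+_{>0}$ are subtraction-free functions of its entries in row $\top$ and in the columns of extremal weight, taken in all the $V_k$. The transposed statement holds for $U^-_{>0}$. The $r$ functions $\log x_{\top\bot}$ are independent linear functions of the parameters.
\end{enumerate}

An upper word $x$ and a lower word $y$ have a Gauss decomposition
\begin{equation}\label{gauss}
xy=\bar y\,e^{\mu(x,y)}\,\bar x,\qquad \omega_k(\mu(x,y))=\log (xy)_{\top\top}\ \text{ in }V_k .
\end{equation}
By (P2), $\mu(x,y)\ge0$, and $\mu(x,y)$ does not decrease when letters are inserted. Commuting one letter at a time in $\mathrm{SL}_2$ shows that $\bar x,\bar y$ are words with the same types as $x,y$. Precisely, let $x=x_1zx_2$, where $z$ is a letter of type $i$ and parameter $p$, and let $y'$ be the lower factor of $x_2y$. Then, with $\bar p$ the corresponding parameter of $\bar x$,
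\begin{equation}\label{letter}
\begin{aligned}
\mu(zx_2,y)-\mu(x_2,y)&=\log\big(1+e^{p+m_i(y')}\big)\,\alpha_i^\vee,\\
\bar p&=p-\tfrac12\alpha_i\big(\mu(x_2,y)+\mu(zx_2,y)\big).
\end{aligned}
\end{equation}
The symmetric formulas hold for $\bar y$, with initial subwords of $y$.

Call a map between vector spaces \emph{tame} if it is at bounded distance from a continuous homogeneous piecewise linear map, its \emph{tropicalization}. Tame maps are closed under composition, and subtraction-free maps are tame in logarithmic coordinates. Thus everything above has a tropical version, in which $\log\sum e^p$ becomes $\max p$ and matrices are multiplied in the $(\max,+)$ sense. We keep the same notation for it. By (P3), a tropical element of $U^\pm_{>0}$ is a continuous function of its matrices, and the matrices of $\bar ye^\mu\bar x$ determine the three factors. Estimates between tropical matrices are meant entrywise. The tropical product is $1$-Lipschitz in each factor.

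\subsection{The Hitchin Component and Positive Curves}
A cyclically ordered tuple of flags is \emph{positive} if it is $G$-equivalent to
\[(B^+,B^-,x_1B^-,\dots,x_1\cdots x_nB^-),\qquad x_j\in U^+_{>0}.\]
Positivity is preserved by rotating or reversing the tuple, by forgetting flags, and by gluing polygons along a side. All these operations are tame in the parameters \cite[Sections 5--8]{FG06}. A Hitchin representation $\rho$ has a continuous equivariant curve $\xi:\partial\Gamma\to G/B^+$ that is positive on cyclically ordered tuples. For $\delta\neq1$, the vector $\ell_\rho(\delta)$ is regular, and $\xi$ sends the fixed points $\delta^+,\delta^-$ to the attracting and repelling flags of $\rho(\delta)$ \cite[Theorems 1.13--1.15]{FG06}.

Let $\xi$ be a positive map on a subset of the circle $\partial\Gamma$. \emph{Arcs} $[b,c]$ are closed and positively oriented, with endpoints in this subset. A \emph{frame} at $(a,b)$ is an element $g\in G$ with $\xi(a)=gB^+$, $\xi(b)=gB^-$, and $\xi(s)\in gU^+_{>0}B^-=gU^-_{>0}B^+$ for $b<s<a$. It is unique up to $\exp\fa$. Write $g^{-1}\xi(s)=x_sB^-=y_sB^+$ with $x_s\in U^+$ and $y_s\in U^-$. For arcs avoiding $a$ and $b$ respectively, put
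\[x^a[s,s']=x_s^{-1}x_{s'}\in U^+_{>0},\qquad y^b[u',u]=y_u^{-1}y_{u'}\in U^-_{>0}.\]
The multiplicative family $x^a$ is the \emph{chart} at $a$, and it determines the configuration. It depends only on the \emph{decoration} $A=gMU^+$ of $\xi(a)$. Replacing $A$ by $A+H:=ge^HMU^+$ replaces $x^a$ by $e^{-H}x^ae^H$. We set
\[m^a_i[J]=m_i(x^a[J]),\qquad P_i(a,b;I,J)=m_i(y^b[I])+m_i(x^a[J]).\]
The number $P_i$ does not depend on the frame. Conjugating by $w_0$ shows that $m_i(y^b[I])=m^b_{i^*}[I]$ up to a constant, and that $P_i(a,b;I,J)=P_{i^*}(b,a;J,I)$. So statements about $x^a$ have counterparts for $y^b$.

A \emph{box} is a product $Q=I\times J=[a',a]\times[b,b']$ of disjoint arcs, viewed as a set of oriented geodesics. In a frame $g$ at $(a,b')$, let $x=x^a[J]$ and $y=y^{b'}[I]$, and define $\mu(Q)=\mu(x,y)$. Then
\begin{equation}\label{box}
xy=\bar y\,e^{\mu(Q)}\,\bar x ,
\end{equation}
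where $(x,\bar y)=(x^a[J],y^b[I])$ in the frame $gx^{-1}$ at $(a,b)$, and $(\bar x,y)=(x^{a'}[J],y^{b'}[I])$ in the frame $gy$ at $(a',b')$. We call $\mu$ the \emph{box function} and write $|\mu|=\varrho\circ\mu$.

Transverse decorated flags $A=gMU^+$ and $A'=g'MU^+$ have an invariant $h=h(A,A')\in\fa$, defined by $g'^{-1}g\in U^+w_0e^hMU^+$. It satisfies $h(A',A)=h^*$ and $h(A+H,A'+H')=h+H+H'^*$. Up to sign, $e^{\omega_k(h)}$ is the pairing of a vector of $V_k$ depending on $A$ with a covector depending on $A'$. For any decorations along the curve,
\begin{align}
\mu([a',a]\times[b,b'])&=h(a',b)+h(a,b')-h(a,b)-h(a',b'),\label{cross}\\
\log x^a[b,c]_{\top\bot}&=\omega_k\big(h(c,b)-h(c,a)-h(a,b)\big).\label{corner}
\end{align}
In particular $\mu$ is additive, and $|\mu|$ is invariant under the flip of the two factors.

A \emph{tropical curve} on $\Lambda\subset\partial\Gamma$ is a compatible family of tropical positive configurations on the finite subsets of $\Lambda$. Equivalently, it is one tropical chart up to conjugation. All the notions above carry over to tropical curves.

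\begin{lemma}\label{basic}
Let $Q=I\times J$ be a box for a tropical curve.
\begin{enumerate}[label=(\alph*)]
\item For $a,a'\in I$ there are decorations such that $x^a[J']=x^{a'}[J']+O(|\mu|(Q))$ for all $J'\subset J$. For $I'\times J'\subset Q$, the number $P_i(a,b;I',J')$ varies by $O(|\mu|(Q))$ as $(a,b)$ ranges over $Q$. The same holds for real curves, after taking logarithms of entries.
\item For $(a,b)\in Q$ we have $P_i(a,b;I,J)\le C|\mu|(Q)$. If $\omega_i(\mu(Q))>0$, then also $P_i(a,b;I,J)\ge-C|\mu|(Q)$.
\item Let $a,b,c$ be distinct. If $I'$ is the arc between $a$ and $c$ avoiding $b$, and $J'$ is the arc between $b$ and $c$ avoiding $a$, then $P_i(a,b;I',J')\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{box}, applied to sub-boxes, and the second line of \eqref{letter}. By (a), it suffices to prove (b) at the corner $(a,b')$. There the upper bound comes from $(xy)_{\top\top}\ge m_i(x)+m_i(y)$ in $V_i$. If $\omega_i(\mu(Q))>0$, then by \eqref{letter} some letter of type $i$ has $p+m_i(y')>0$, which gives the lower bound.

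For (c) we may take a real triple with $b<c<a$, so that $xB^-=yB^+$ for $x=x^a[J']$ and $y=y^b[I']$. Write $x=\exp(e^p\mathsf e_i)x'$ as a reduced word. In $V_i$ we have $x'_{\top\bot}=0$, and $\omega_i-2\alpha_i$ is not a weight. Hence the entries of weights $\omega_i-\alpha_i$ and $\omega_i$ in column $\bot$ of $x$ have ratio $e^{-p}$. This column is proportional to column $\top$ of $y$, where the ratio is $e^{m_i(y)}$. So $m_i(y)=-p\ge-m_i(x)$.
\end{proof}

\subsection{Geodesic Currents}
For Hitchin $\rho$, the box function extends to an $\fa$-valued measure $\mu^\rho$. The measure $|\mu^\rho|$ is a geodesic current whose intersection number with $\delta$ is a universal multiple of $\varrho(\ell_\rho(\delta))$; see \cite{MZ19}. Currents with bounded intersection with a filling curve form a compact set \cite{Bon88}, and a current is determined by its intersection numbers with closed curves \cite{Ota90}. Therefore, if $t_n\to\infty$ and $\ell_{\rho_n}/t_n\to\ell_0$ pointwise, then $|\mu^{\rho_n}|/t_n$ converges to a current $\nu$ that depends only on $\ell_0$. We call $\nu$ \emph{the current of $\ell_0$}.

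Every atom of a current is an axis $(\delta^-,\delta^+)$, and the geodesics with a given endpoint carry no mass apart from such an atom \cite[Section 8.2]{Mar16}.

\subsection{Cell-like Maps}\label{celllike}
A compact subset $K$ of a manifold, possibly with boundary, is \emph{cell-like} if each neighborhood of $K$ contains a smaller one whose inclusion is null-homotopic. This property does not depend on the embedding, and it holds when $K$ is contractible. Let $\pi:S^n\to Y$ be a continuous surjection onto a finite-dimensional metric space, with cell-like fibers. Then $Y$ is an ANR, and maps of discs into $Y$ lift to $S^n$ up to an arbitrarily small error \cite{Lac77,Dav86}.

\begin{thm}[Edwards \cite{Edw16}, see also \cite{Dav86}]\label{edwards}
Suppose moreover that $n\ge5$ and that any two maps of the $2$-disc into $Y$ can be approximated by maps with disjoint images. Then $\pi$ is a uniform limit of homeomorphisms.
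\end{thm}

\section{Main results}

We first construct the coordinates (Proposition \ref{coords}) and identify a fiber of $L$ with a set of invariant tropical curves sharing one box function (Proposition \ref{fiber}). Recurrence of the geodesic flow shows that each such curve is determined by $r$ upper semicontinuous functions, its densities (Lemma \ref{density}). The key point is that convex combinations of densities still satisfy \eqref{box} (Proposition \ref{flat}). The reason is that, in a small box, the maxima defining the relevant matrix entries are nearly attained at the ends of two geodesics that depend only on the box function. Convexity of the fiber follows (Proposition \ref{convex}), and we conclude with Theorem \ref{edwards}.

Fix $\gamma\in\Gamma$ representing a nonseparating simple closed curve, and put $o=\gamma^-$ and $\Lambda=\Gamma o$. Complete $\gamma$ to a maximal geodesic lamination by adding $3|\chi(S)|$ leaves, called \emph{edges}, which spiral so that their lifts have both ends in $\Lambda$. The \emph{kind} of an oriented edge records the side from which each of its ends approaches $\gamma$. Orient the edges so that at most three kinds occur. For each edge $E$ fix an oriented lift $(\delta_Eo,o)$, and set $h_E=h(\rho(\delta_E)A,A)$, where $A$ is a decoration of $\xi(o)$. Let $\Xi$ be the list of the differences $h_E-h_{E'}$ over pairs of edges of the same kind. It does not depend on $A$.

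\begin{prop}[Coordinates]\label{coords}
There is a homeomorphism $\tau\mapsto\rho_\tau$ from $\R^N$ to $\Hit(S,G)$ such that the configuration of $\xi$ on each finite subset of $\Lambda$, and each $\ell_{\rho_\tau}(\delta)$, is a tame function of $\tau$. The map $\Xi$ is linear in $\tau$, of rank at least $3r$.
\end{prop}

\begin{proof}
Put $\lambda=\ell_\rho(\gamma^{-1})$, so that $\rho(\gamma)A=A-\lambda$. For each complementary triangle, fix a lift with vertices $\delta_1o,\delta_2o,\delta_3o$ and record the decorated triple $(\rho(\delta_j)A)_j$.

A decorated positive triple $(a,b,c)$ is freely parametrized by $h(c,a)$, $h(a,b)$ and the parameters of $x^a[b,c]$. In these coordinates, a change of decorations is a translation depending linearly on the change. By (P3) and \eqref{corner}, the invariants of the three sides form a surjective linear map to $\fa^3$. In our situation the invariant of each side equals some $h_E$ or $h_E^*$, plus fixed integer multiples of $\lambda$ and $\lambda^*$. These linear conditions define a vector space of data $(\lambda,(h_E),\text{triples})$, on which $\lambda$ and the $h_E$ are independent. Let $D$ be its quotient by changes of $A$, and let $D^+$ be the cone where all $\alpha_i(\lambda)>0$. We have defined a continuous map $\Hit(S,G)\to D^+$.

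To invert it, start from a point of $D^+$. Gluing translates of the decorated triples gives a positive configuration on the vertices of each region cut out by the lifts of $\gamma$. Two adjacent regions share one vertex, say $o$. Let $(o,b)$ and $(o,c)$ be lifted edges on the two sides, with $\gamma^+\in[b,c]$. In the chart $x=x^o$ given by $A$, we have $x[\gamma J]=e^{-\lambda}x[J]e^\lambda$ on each side. Hence the limit
\begin{equation}\label{bridge}
x[b,c]=\lim_{n\to\infty}x[b,\gamma^nb]\;x[\gamma^nc,c]
\end{equation}
exists in $U^+_{>0}$. It defines a decorated triple on $(o,b,c)$; we call such triples and their translates \emph{bridges}. Every finite subset of $\Lambda$ lies in a polygon made of finitely many triangles and bridges. We thus obtain a $\Gamma$-invariant positive configuration on $\Lambda$. Since positive triples have trivial stabilizer, it is equivariant under a unique representation, which depends continuously on the data.

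If the data come from a Hitchin representation, we recover it, because $\xi$ is continuous at $\gamma^+$. As $D^+$ is connected, all the representations constructed are Hitchin. The flag at $o$ is the repelling flag of $\rho(\gamma)$, since $\rho(\gamma)A=A-\lambda$. So the two constructions are mutually inverse, and $\dim D=N$.

Choose linear coordinates on $D$ consisting of the $\alpha_i(\lambda)$ and $N-r$ others, so that $\Xi$ depends only on the latter. The rank of $\Xi$ is at least $(3|\chi(S)|-3)r\ge3r$. Define $\tau$ by replacing $\alpha_i(\lambda)$ with $z_i\in\R$, where
\[\alpha_i(\lambda)=\log(1+e^{z_i}).\]
The triangles are tame in $\tau$. For the bridges, \eqref{bridge} gives
\begin{equation}\label{recursion}
x[b,c]=x[b,\gamma b]\;e^{-\lambda}x[b,c]e^{\lambda}\;x[\gamma c,c].
\end{equation}
Consider an entry of $x[b,c]$ that raises weights by $\kappa\neq0$. Equation \eqref{recursion} expresses $1-e^{-\kappa(\lambda)}$ times this entry as a polynomial with nonnegative coefficients in the entries of smaller height, the entries of the two outer factors, and the $e^{-\alpha_i(\lambda)}$. Now $e^{\kappa(\lambda)}-1$ is a polynomial in the $e^{z_i}$ with nonnegative coefficients. By induction on the height and (P3), bridges are tame. Hence so are all finite configurations.

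Finally, given $\delta\neq1$, choose an arc $[b,a]$ with ends in $\Lambda$ that contains $\delta^+$ in its interior and avoids $\delta^-$. In a frame at $(a,b)$ we have $\rho(\delta)=x^a[b,\delta b]\,y^{\delta b}[\delta a,a]\,e^H$. The vector $H$ is found by comparing the charts at $a$ and $\delta a$, so all three factors are tame. The spectral radius of this product on $V_k$ is $e^{\omega_k(\ell_\rho(\delta))}$. It is comparable to $\max_{j\le\dim V_k}(\operatorname{tr}\rho(\delta)^j)^{1/j}$, whose logarithm is tame by (P2).
\end{proof}

Tropicalizing, we obtain a $\Gamma$-invariant tropical curve $T(\tau)$ on $\Lambda$, and the map $L(\tau)=\lim_{t\to\infty}\ell_{\rho_{t\tau}}/t$. By \eqref{recursion}, the curve $T(\tau)$ satisfies
\begin{equation}\label{collar}
m^o_i[b,c]=\max\big(m^o_i[b,\gamma b],\,m^o_i[\gamma c,c]\big)+\max(0,-z_i).
\end{equation}
If all $z_i\ge0$, the factors $1-e^{-\kappa(\lambda)}$ tropicalize to $0$. The same induction on the height then shows that $T(\tau)$ satisfies \eqref{bridge}.

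Next, we record which invariants are determined by lengths.

\begin{lemma}\label{pairing}
Let $\ell_0$ be in the image of $L$, with current $\nu$. Then $\Xi$ is constant on $L^{-1}(\ell_0)$. If the axis of $\gamma$ is not an atom of $\nu$, then all $T(\tau)$ with $L(\tau)=\ell_0$ have the same box function. It is given by an $\fa$-valued measure $\mu\ge0$ with $|\mu|=\nu$.
\end{lemma}

\begin{proof}
For Hitchin $\rho$ and $b\ne a,\delta a$, put
\[\beta(\delta;a,b)=h(\rho(\delta)A_a,A_b)-h(A_a,A_b),\]
where $A_a,A_b$ are any decorations of $\xi(a),\xi(b)$. Then $\beta(\delta;a,\delta^-)=\ell_\rho(\delta)$ and $\beta(\delta\eta;a,b)=\beta(\delta;\eta a,b)+\beta(\eta;a,b)$. By \eqref{cross}, moving $b$ to a nearby $b'$ changes $\beta$ by $\pm\mu^\rho([a,\delta a]\times[b,b'])$, and moving $a$ to a nearby $a'$ changes it by $\pm\mu^\rho([a,a']\times[b,\delta^{-1}b])$. In this proof, arcs are unoriented and are chosen to avoid the other factor.

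Choose $\eta_j\in\Gamma$ with $\eta_j^+\to a$ and $\eta_j^-\to b$. Passing to high powers, we also have $\eta_ja\to a$ and $(\delta\eta_j)^-\to b$. The identities above show that
\[\ell_\rho(\delta\eta_j)-\ell_\rho(\eta_j)-\beta(\delta;a,b)\]
is a signed sum of the $\mu^\rho$-masses of three boxes independent of $\rho$. As $j\to\infty$, these boxes shrink to $[a,\delta a]\times\{b\}$ or to $\{a\}\times[b,\delta^{-1}b]$. If both segments are $\nu$-null and $L(\tau)=\ell_0$, it follows that
\[\lim_{t\to\infty}\beta_{\rho_{t\tau}}(\delta;a,b)/t=\lim_{j\to\infty}\big(\ell_0(\delta\eta_j)-\ell_0(\eta_j)\big).\]

We have $h_E-h_{E'}=\beta(\delta_E\delta_{E'}^{-1};\delta_{E'}o,o)$. For edges of the same kind, neither segment contains an axis, so both are null. This proves the first claim.

If the axis of $\gamma$ is not an atom, the geodesics with an end in $\Lambda$ form a null set. The box function is a difference of two values of $\beta$, because $\Lambda$ is a single orbit. So it is determined by $\ell_0$. It agrees with any subsequential limit $\mu$ of $\mu^{\rho_{t\tau}}/t$, since the boundaries of our boxes are null.
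\end{proof}

The hypothesis on $\gamma$ can always be arranged.

\begin{lemma}\label{crossing}
Let $\nu$ be the current of a limit $\ell_0=\lim\ell_{\rho_n}/t_n$ with $t_n\to\infty$. The number of pairwise crossing geodesics of $\supp\nu$ in any one box is bounded in terms of $G$. Moreover, some nonseparating simple closed geodesic is not an atom of $\nu$.
\end{lemma}

\begin{proof}
Pass to a subsequence so that $\omega_k(\mu^{\rho_n})/t_n\to\mu_k$ for each $k$; then $\nu=\sum\mu_k$. Suppose a box contains $d=\dim V_k$ pairwise crossing geodesics of $\supp\mu_k$. Then there are $s_0<\dots<s_d<u_0<\dots<u_d$ such that the interior of each $[u_{p-1},u_p]\times[s_{p-1},s_p]$ has positive $\mu_k$-mass. The square matrix of pairings $\pm e^{\omega_kh(u_p,s_q)}$ for $\rho_n$ has size $d+1$, so it is singular. On the other hand, by \eqref{cross}, removing an inversion from a permutation does not decrease the modulus of its term in the determinant. Removing the last inversion multiplies the modulus by at least $e^{ct_n}$, for some $c>0$. So the diagonal term dominates for large $n$, a contradiction.

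A one-holed torus in $S$ contains infinitely many nonseparating simple closed geodesics through one fixed point of its elliptic involution. Infinitely many of their lifts lie in one box and cross pairwise, so they cannot all be atoms.
\end{proof}

From now until the end of Proposition \ref{convex}, we fix $\ell_0$ in the image of $L$ and assume that the axis of $\gamma$ is not an atom of its current $\nu$. Let $F=L^{-1}(\ell_0)$, let $\mu$ be as in Lemma \ref{pairing}, and put
\[\mu_i=\omega_i\circ\mu,\qquad \lambda_i(\delta)=\alpha_i(\ell_0(\delta^{-1}))=\lambda_{i^*}(\delta^{-1})\ge0.\]
We call a $\Gamma$-invariant tropical curve on $\Lambda$ \emph{admissible} if its box function is $\mu$ and, for each box $I\times J$ and each $a\in I\cap\Lambda$,
\begin{equation}\label{growth}
\sup\Big\{\big|m^a_i[\delta J']-m^a_i[J']+\lambda_i(\delta)\big| \;:\; J'\subset J,\ (\delta^-,\delta^+)\in I\times J\Big\}<\infty .
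\end{equation}
For a Hitchin representation the analogous expression vanishes when $a=\delta^-$. By Lemma \ref{basic}(a), the curve $T(\tau)$ is therefore admissible for $\tau\in F$, with supremum at most $C\nu(I\times J)$.

The \emph{densities} of an admissible curve at $a\in\Lambda$ are the upper semicontinuous functions on $\partial\Gamma\setminus\{a\}$ given by
\[\phi^a_i(s)=\inf\{m^a_i[J]: s\in\operatorname{int}J\}\in[-\infty,\infty).\]
Changing the decoration adds constants to them. We define $P_i(a,b;u,s)$ in the same way, by shrinking $I$ to $u$ and $J$ to $s$. The next lemma says that densities have no isolated peaks.

\begin{lemma}[Recurrence]\label{density}
Consider an admissible curve, and let $a\in\Lambda$.
\begin{enumerate}[label=(\roman*)]
\item For each $s\neq a$ there are pairwise disjoint arcs $J_n\to s$ with $m^a_i[J_n]\to\phi^a_i(s)$ for all $i$. If $s=\delta^+$, they can be taken on the side of the axis that contains $a$, and on either side if the axis is not an atom.
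\item If $\lambda_i(\delta)=0$ and $\delta a\ne a$, then $P_i(\delta^{-n}a,\delta^na;\delta^-,\delta^+)\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any arcs $J_n\to s$ satisfy $\limsup m_i^a[J_n]\le\phi_i^a(s)$. So only the types with finite density at $s$ need attention.

\textbf{Case 1}: $s$ has trivial stabilizer. The ray towards $s$ accumulates in $T^1S$ on a non-closed geodesic. Indeed, if it accumulates on a closed one, it leaves a fixed neighborhood of it after arbitrarily long stays, and the exit points accumulate on a spiraling geodesic. So there are distinct $\delta_n$, with $\delta_n^{-1}$ following the ray, such that $\delta_n(a,s)$ converges to a geodesic that is not an atom. Surround this geodesic by a box $I\times J$ of mass less than $\varepsilon$.

The neighborhoods $\delta_n^{-1}J$ shrink to $s$. By invariance, for all large $n$,
\[m_i^{\delta_na}[J]-\phi_i^{\delta_na}(\delta_ns)\le\varepsilon .\]
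By Lemma \ref{basic}(a), we may replace the base point by $\delta_{n'}a$, for any large $n'\ne n$, at a cost of $C\varepsilon$. Translating back, the point $s'=\delta_{n'}^{-1}\delta_ns\ne s$ lies in $\delta_{n'}^{-1}J$ and satisfies $\phi^a_i(s')\ge\phi_i^a(s)-C\varepsilon$ for all $i$. Small arcs around such points prove (i).

\textbf{Case 2}: $s=\delta^+$. Suppose first that $a\neq\delta^-$. If $\lambda_i(\delta)>0$, then $\phi_i^a(s)=-\infty$ by \eqref{growth}. So let $\lambda_i(\delta)=0$. Put $a_n=\delta^na$, and let $J_n$ be the arc between $a_n$ and $a_{n+1}$ avoiding $\delta^\pm$. The sequence $p_n=m^a_i[J_n]$, $n\geq1$, is bounded by \eqref{growth}. By invariance and Lemma \ref{basic}(a), for $k,q\ge0$,
\[p_{n+k+q}-p_{n+k}=m_i^{a_{-k}}[J_{n+q}]-m_i^{a_{-k}}[J_n]=p_{n+q}-p_n+O(\varepsilon_n),\]
where $\varepsilon_n=\nu\big(\bigcup_{j<0}J_j\times\bigcup_{j\ge n}J_j\big)\to0$. Averaging over $k=0,q,2q,\dots$ gives $p_{n+q}-p_n=O(\varepsilon_n)$. Thus $p_n$ converges, and we set $d^+=\phi^a_i(\delta^+)-\lim p_n\ge0$. Define $d^-\ge0$ in the same way for $\delta^{-1}$ and the type $i^*$.

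Let $\Pi_n=P_i(a_{-n},a_n;J_{-n},J_n)$. Apply Lemma \ref{basic}(c) to the points $a_{-n},a_n,a$. By invariance and the convergence just proved, the quantity appearing there is $\Pi_n+o(1)$. So $\liminf\Pi_n\ge0$.

Next, let $R$ be an arc with endpoint $a$ that contains $\delta^+$ in its interior and avoids $\delta^-$. Lemma \ref{basic}(b) for the box $J_{-n}\times\delta^nR$ gives
\[\Pi_n+d^++o(1)\le C\nu(J_0\times\delta^{2n}R)\longrightarrow0 .\]
Hence $d^+=0$ and $\Pi_n\to0$. Symmetrically $d^-=0$. This proves (ii), and (i) on the side of $a$.

If the axis is not an atom, then $\nu(I\times J)\to0$ for fixed $I$ as $J$ shrinks to $s$. By Lemma \ref{basic}(a), arcs that work for one base point then work for all. This gives both sides, and it covers $a=\delta^-$, in which case the axis is a lift of $\gamma$.
\end{proof}

We can now recover a curve from its densities. Let $\phi=(\phi_i)$ be upper semicontinuous functions on an arc $J$. The \emph{block} at $s\in J$ is the tropical word that lists the letters of type $i$ and parameter $\phi_i(s)$, for all $i$ with $\phi_i(s)>-\infty$, and repeats this list a fixed large number of times. For a finite set $Z\subset J$, multiply the blocks at the points of $Z$ in order. Let $X(\phi,J)$ be the supremum of the resulting matrices. Each of its entries has the form
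\[\max\ \big(\phi_{i_1}(s_1)+\dots+\phi_{i_n}(s_n)\big),\]
taken over chains $s_1\le\dots\le s_n$ in $J$ and over a finite list of sequences of types. The maxima are attained, so $X(\phi,J)$ is the word of any sufficiently large $Z$. It is multiplicative in $J$, convex in $\phi$, and Lipschitz in $\phi$ for the uniform norm. Define $Y(\psi,I)$ likewise, with lower words read in the opposite direction.

For an admissible curve,
\begin{equation}\label{lpp}
x^a[J]=X(\phi^a,J).
\end{equation}
To prove $\le$, subdivide $J$ finely, bound each parameter by $m^a_i$ of its sub-arc, and pass to a limit of the maximizing chains. To prove $\ge$, use Lemma \ref{density}(i) to replace the points of a chain by disjoint sub-arcs of $J$ in the right order. This is possible at the endpoints of $J$ too, since they are ends of axes that are not atoms. In particular, $m^a_i[J]=\max_J\phi_i^a$, so $\phi^a_i$ is finite on a dense set.

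\begin{prop}\label{fiber}
The map $\tau\mapsto T(\tau)$ is a bijection from $F$ to the set of admissible curves. On $F$, the point $\tau$ is a continuous function of the restriction of $T(\tau)$ to a fixed finite set. Moreover, $L^{-1}(0)=\{0\}$ and $F$ is compact.
\end{prop}

\begin{proof}
By Lemma \ref{density}(i), the chains in \eqref{lpp} can be moved off $\gamma^+$ with arbitrarily small loss. So every admissible curve satisfies \eqref{bridge}. For $\tau\in F$, comparison with \eqref{collar} gives $z_i\ge0$, and hence $z_i=\lambda_i(\gamma)$. The other coordinates are read off from finitely many decorated triangles. This proves injectivity and continuity.

Conversely, an admissible curve $T$ has tropical data in $D$, with $\alpha_i(\lambda)=\lambda_i(\gamma)\ge0$ by \eqref{growth}. Define $\tau$ from these data, taking $z_i=\lambda_i(\gamma)$. The curves $T$ and $T(\tau)$ have the same decorated triangles and both satisfy \eqref{bridge}, so they coincide. This curve satisfies \eqref{growth} both for $\ell_0$ and for $L(\tau)$. Applying this to the powers of $\delta$ gives $L(\tau)=\ell_0$.

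If $\ell_0=0$, then $\nu=0$, so our standing assumption holds for every $\gamma$. The supremum in \eqref{growth} vanishes for $T(\tau)$. Every sub-arc of $J$ contains some $\delta J$ as in \eqref{growth}, so the densities are constant. By \eqref{lpp}, $T(\tau)=T(0)$, and hence $\tau=0$. By compactness of the unit sphere, finitely many components of $L$ have no common zero on it. Homogeneity now shows that every fiber is compact.
\end{proof}

The next two lemmas describe what all admissible curves have in common.

\begin{lemma}\label{bounded}
Let $a\in\Lambda$ and let $J_0$ be an arc avoiding $a$. The densities $\phi_i^a$ and $\phi_i'^a$ of two admissible curves are finite at the same points. On these points of $J_0$, their difference has oscillation bounded independently of the curves.
\end{lemma}

\begin{proof}
Choose a geodesic that separates $a$ from $J_0$ and is dense in $T^1S$. Every oriented geodesic has a translate crossing it towards $J_0$. By compactness of $T^1S$, there is a box $I\times J$, with $a\in I$ and $J_0\subset\operatorname{int}J$, whose interior meets every $\Gamma$-orbit of geodesics.

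For $s\in J_0$ we can thus find $\delta_n$, following the ray to $s$, such that $\delta_n^{-1}(a,s)$ converges in the interior of $I\times J$. Then $(\delta_n^-,\delta_n^+)\in I\times J$ for large $n$, and the neighborhoods $\delta_nJ$ shrink to $s$. By Proposition \ref{fiber}, every admissible curve satisfies
\[m^a_i[\delta_nJ]=m^a_i[J]-\lambda_i(\delta_n)+O(\nu(I\times J)).\]
Now let $n\to\infty$.
\end{proof}

\begin{lemma}\label{leaf}
Let $l=(u,s)$ lie in the interior of the box $[a',a]\times[b,b']$. Suppose that $l\in\supp\mu_i$ is not an atom of $\nu$, or that $l=(\delta^-,\delta^+)$ with $\lambda_i(\delta)=0$. Then every admissible curve satisfies
\begin{align*}
P_i(a,b;u,s)&=O\big(\nu(([u,a]\times[b,s])\setminus\{l\})\big),\\
P_i(a',b';u,s)&=O\big(\nu(([a',u]\times[s,b'])\setminus\{l\})\big).
\end{align*}
Every atom of $\mu_i$ is of the second form.
\end{lemma}

\begin{proof}
In the first case, apply both bounds of Lemma \ref{basic}(b) to boxes shrinking to $l$, and move the base point by Lemma \ref{basic}(a). In the second case, move the base point from $(a,b)$ to $(\delta^{-n}a,\delta^na)$, one coordinate at a time. The boxes swept out avoid $l$, and Lemma \ref{density}(ii) applies. The other corner is treated in the same way.

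If $l$ is an atom of $\mu_i$, the lower bound in Lemma \ref{basic}(b) shows that $\phi_i^a(s)$ is finite. So $\lambda_i(\delta)=0$ by \eqref{growth}.
\end{proof}

We come to the key step. Given a box $Q=I\times J=[a',a]\times[b,b']$ and an admissible curve, let $\phi,\psi,\bar\psi,\bar\phi$ be the densities of the factors $x,y,\bar y,\bar x$ in \eqref{box}. By \eqref{lpp},
\begin{equation}\label{flatness}
X(\phi,J)\,Y(\psi,I)=Y(\bar\psi,I)\,e^{\mu(Q)}\,X(\bar\phi,J).
\end{equation}

\begin{prop}[Interpolation]\label{flat}
Equation \eqref{flatness} holds for every convex combination of the quadruples $(\phi,\psi,\bar\psi,\bar\phi)$ of two admissible curves.
\end{prop}

\begin{proof}
By a \emph{piece} we mean a compact set $K\subset\supp\nu$ of geodesics with no end in $\Lambda$, of one of two sorts.
\begin{itemize}
\item $K$ is a single atom $(\delta^-,\delta^+)$. We then put $\Theta=\{i:\lambda_i(\delta)=0\}$.
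\item $K$ contains no atom and no crossing pair, and $\Theta=\{i:l\in\supp\mu_i\}$ is the same for all $l\in K$.
\end{itemize}
In both cases $\mu|_K$ takes values in the span $\fa_\Theta$ of the $\alpha_j^\vee$, $j\in\Theta$. Let $w$ be the longest element of the Weyl group of $\Theta$. In Steps 1--3 we assume that $K\subset Q$ is a piece or is empty, and that $\eta>\nu(Q\setminus K)$. We prove \eqref{flatness} up to $O(\eta)$.

\textbf{Step 1}: \emph{Common maximizers.} Suppose $K$ is nonempty. Its geodesics are nested. Let $(u_1,s_1)$ be the one closest to $(a,b)$, and $(u_2,s_2)$ the one closest to $(a',b')$. For an admissible curve and $j\in\Theta$, Lemma \ref{leaf} gives
\begin{equation}\label{ends}
\phi_j(s_1)+\bar\psi_j(u_1)=O(\eta),\qquad \bar\phi_j(s_2)+\psi_j(u_2)=O(\eta).
\end{equation}
Define $H\in\fa_\Theta$ by $\alpha_j(H)=\phi_j(s_1)+\psi_j(u_2)$ for $j\in\Theta$.

In $V_k$, descend from the weight $\omega_k$ to $w\omega_k$ by letters at $u_2$, and return by letters at $s_1$. This gives
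\[\omega_k(H-wH)\le(xy)_{\top\top}=\omega_k(\mu(Q)).\]
In $V_{k^*}$, ascend from $-\omega_k$ to $-w\omega_k$ by letters of $\bar x$ at $s_2$, and return by letters of $\bar y$ at $u_1$. By \eqref{ends},
\[0=(xy)_{\bot\bot}=(\bar ye^{\mu(Q)}\bar x)_{\bot\bot}\ge-\omega_k(H-wH)-\omega_k(w\mu(Q))-O(\eta).\]
Sum the last inequality over $k$. Since $-w$ permutes the simple coroots of $\Theta$, we get $\varrho(H-wH)\ge\varrho(\mu(Q))-O(\eta)$. Together with the first inequality, this yields
\begin{equation}\label{key}
H-wH=\mu(Q)+O(\eta).
\end{equation}

If $K$ is an atom, we also have
\begin{equation}\label{dominant}
\alpha_j(H)\ge-O(\eta)\qquad(j\in\Theta).
\end{equation}
Indeed, by Lemma \ref{density}(i), $\bar\psi_j(u_1)$ is approached on arcs between $u_1$ and $a$. On these arcs $y$ and $\bar y$ differ by $O(\eta)$, by \eqref{letter}. So $\psi_j(u_1)\ge\bar\psi_j(u_1)-O(\eta)$, and \eqref{ends} gives the claim.

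\textbf{Step 2}: \emph{Commuting the interpolated words.} From now on the four densities are the convex combinations. The relations \eqref{ends}--\eqref{dominant} are linear, so they persist. So does the following consequence of \eqref{letter}, and its analogue for $\bar\psi$:
\begin{equation}\label{transport}
\bar\phi_i(s)=\phi_i(s)-\alpha_i\big(\mu(I\times[s,b'])\big)+O\big(\nu(I\times\{s\})\big).
\end{equation}
For every sub-box $I'\times J'$ with corner $(a,b')$, we claim that
\begin{equation}\label{sandwich}
\mu_k(I'\times J')-O(\eta)\le\big(X(\phi,J')Y(\psi,I')\big)_{\top\top}\le\mu_k(I'\times J').
\end{equation}
The upper bound holds by convexity. The lower bound follows from \eqref{key} for the sub-box if it meets $K$, and is trivial otherwise.

Cut $I$ and $J$ at finitely many points of $\Lambda$ so that, unless $K$ is an atom, each resulting strip carries at most $\eta$ of the mass of $K$. Choose finite sets in $J$ and $I$ that realize $X$ and $Y$, for all four densities, on all arcs between cut points. Include the ends of $K$ if it is an atom. Let $x,y$ now denote the block words of $\phi,\psi$ on these sets, and commute them as in \eqref{gauss}.

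Let $x_2$ be a terminal subword of $x$ that starts in, or just after, the block at $s$. By \eqref{sandwich} and monotonicity under insertion of letters,
\[\mu(x_2,y)=\mu(I\times[s,b'])+O(\eta),\]
unless $K$ is an atom and $s=s_1$. (If $K$ is an atom and $s<s_1$, the lower bound comes from \eqref{key}.) With this exception, \eqref{letter} and \eqref{transport} show that the block of $\phi$ at $s$ turns into the block of $\bar\phi$ at $s$, with parameters correct up to $O(\eta)$. The same holds for $\psi$, and $\mu(x,y)=\mu(Q)+O(\eta)$. This proves \eqref{flatness} up to $O(\eta)$ when $K$ is not an atom.

\textbf{Step 3}: \emph{An atom.} It remains to follow the blocks at the two ends of the atom. Their types are exactly $\Theta$. Split each of $x,y$ into this block and the parts before and after it. The commutation then consists of nine smaller ones, whose torus factors are nonnegative and have sum at most $\mu(Q)$. By \eqref{sandwich}, those performed before the two blocks meet have factors $O(\eta)$. So, up to errors $O(\eta)$ and a conjugation, the central product is $x_0\,e^{-H}y_0e^H$. Here $x_0,y_0$ are the blocks with all parameters zero, and by \eqref{dominant} we may assume $\alpha_j(H)\ge0$ for $j\in\Theta$.

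Consider the entries of $x_0e^{-H}y_0$ in row $\top$ or column $\top$ at the extremal weights for $\Theta$. They all equal $-\omega_k(wH)$, because the best path passes through the weight $w\omega_k$. By (P3) for the Levi subgroup, $x_0e^{-H}y_0=y_0e^{-wH}x_0$. That is,
\[x_0\cdot e^{-H}y_0e^H=y_0\cdot e^{H-wH}\cdot e^{-H}x_0e^H .\]
By \eqref{ends}, the outer factors on the right are the blocks of $\bar\psi$ and $\bar\phi$, up to $O(\eta)$. By \eqref{key}, the remaining commutations have torus factors $O(\eta)$, so they change these blocks by $O(\eta)$. Thus \eqref{flatness} again holds up to $O(\eta)$.

\textbf{Step 4}: \emph{An arbitrary box.} Order the geodesics of $Q$ by strict inequality in both coordinates, so that comparable means crossing. By Lemma \ref{crossing}, chains in $Q\cap\supp\nu$ have bounded length. Sorting geodesics by the longest chain that ends at them partitions this set into finitely many Borel sets without crossings. By inner regularity, for each $\varepsilon>0$ there are finitely many disjoint pieces whose union $K_*$ satisfies $\nu(Q\setminus K_*)<\varepsilon$.

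Subdivide $Q$ by a grid with coordinates in $\Lambda$, so fine that each cell meets at most one piece. For either admissible curve, \eqref{flatness} for $Q$ is obtained by applying \eqref{flatness} to the cells one at a time, and the torus factors that occur are the same for both curves. Perform the same moves on the convex combinations. A cell $Q'$ contributes an error $O(\nu(Q'\setminus K_*))$, and the errors add because the product is $1$-Lipschitz in each factor. The total is $O(\varepsilon)$, and $\varepsilon$ was arbitrary.
\end{proof}

We now assemble the interpolated charts into a curve.

\begin{prop}[Convexity]\label{convex}
A convex combination of the densities of two admissible curves is the density of an admissible curve. Consequently, $F$ is homeomorphic to a compact convex subset of a Euclidean space.
\end{prop}

\begin{proof}
Let the two curves have charts $x^a$ and $x'^a$, and put $\phi^a_\theta=(1-\theta)\phi^a+\theta\phi'^a$ with $0<\theta<1$. By Lemma \ref{bounded}, each component of $\phi_\theta^a$ is finite on a dense set. So $X(\phi^a_\theta,\cdot)$ is the chart at $a$ of a tropical curve $T^a$. We show that $T^a$ does not depend on $a$.

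First let $a,a'$ lie outside an arc $J$, and let $I$ be the arc between them avoiding $J$. Cut $J$ into finitely many arcs $J_j$. The identities of Proposition \ref{flat} for the boxes $I\times J_j$ say that $(X(\phi_\theta^a,J_j))_j$ and $(X(\phi_\theta^{a'},J_j))_j$ are parts of the charts at $a$ and $a'$ of one tropical configuration. Hence $T^a$ and $T^{a'}$ agree on $J\cap\Lambda$.

Next we compute the box function. In $V_k$, put
\[d(J)=(1-\theta)\,x^a[J]_{\top\bot}+\theta\,x'^a[J]_{\top\bot}-X(\phi^a_\theta,J)_{\top\bot}.\]
This does not depend on the decorations. Nor does it depend on $a\notin J$, because the $\top\bot$ entry of \eqref{flatness} reads $X(\phi,J)_{\top\bot}=\mu_k(Q)+X(\bar\phi,J)_{\top\bot}$. So $d$ is $\Gamma$-invariant. For $a<b<c<c'$, equations \eqref{cross} and \eqref{corner} and the monotonicity of $X$ in $J$ give
\[d([b,c'])\le d([b,c])+\mu_k([c,c']\times[a,b]).\]
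The last term tends to zero as $a\to b$. Arguing likewise at the other end, we see that enlarging an arc cannot increase $d$. Every arc has a translate inside every other, so $d$ is constant. By \eqref{cross} and \eqref{corner}, the box function of $T^a$ therefore agrees with $\mu$ on all boxes having $a$ as one of their four endpoints.

Now take a finite set $Z=\{s_0<\dots<s_n\}\subset\Lambda$ with $n\geq2$. We have seen that $T^a|_Z$ is the same for all $a\notin[s_0,s_n]$. Apply Lemma \ref{basic}(a) to $T^a$ and to the two given curves. It shows that, up to conjugation, both the chart of $T^a|_Z$ at $s_0$ and $X(\phi_\theta^{s_0},\cdot)$ are within $O(\nu([a,s_0]\times[s_1,s_n]))$ of $X(\phi_\theta^a,\cdot)$ on the arcs $[s_j,s_{j+1}]$, $j\ge1$. Letting $a\to s_0$, we get $T^a|_Z=T^{s_0}|_Z$. Letting $a\to s_n$ instead, we get $T^a|_Z=T^{s_n}|_Z$. So cyclically adjacent base points in $Z$ give the same configuration on $Z$. Hence all the $T^a$ coincide.

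The resulting curve is $\Gamma$-invariant and has box function $\mu$. It satisfies \eqref{growth} by Lemma \ref{bounded}. Its densities are $\phi_\theta^a$, by upper semicontinuity. This proves the first claim.

For the second, normalize each $\phi_i^o$ to vanish at a fixed point where it is finite. The normalized densities of admissible curves form a convex set $\Phi$. By Lemma \ref{bounded}, their differences are locally uniformly bounded. By \eqref{lpp} and Proposition \ref{fiber}, the natural map $\Phi\to F\subset\R^N$ is a bijection, and it is continuous for locally uniform convergence. Invariance of domain shows that $\Phi$ contains no $(N+1)$-simplex. So $\Phi$ is a bounded convex set in a finite-dimensional affine space.

It remains to see that $\Phi$ is closed. Let $\phi^{(n)}\to\phi$, and pass to a subsequence whose images converge to $\tau\in F$. Then $\phi$ is upper semicontinuous, and $\max_J\phi_i$ equals $m^o_i[J]$ for $T(\tau)$, up to a constant independent of $J$. So $\phi$ is the normalized density of $T(\tau)$. Thus $\Phi$ is compact and $\Phi\to F$ is a homeomorphism.
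\end{proof}

We can now finish the proofs of Theorems \ref{A} and \ref{B}.

\begin{thm}
The map $\tau\mapsto\rho_\tau$ extends to a continuous surjection $\pi$ from the radial compactification $\R^N\cup S^{N-1}$ onto $\cHit(S,G)$, with cell-like fibers. The space $\cHit(S,G)$ is homeomorphic to a closed ball with interior $\Hit(S,G)$.
\end{thm}

\begin{proof}
Suppose $\tau_n\to\infty$ and $\tau_n/\|\tau_n\|\to v$. By Propositions \ref{coords} and \ref{fiber}, $\ell_{\rho_{\tau_n}}/\|\tau_n\|\to L(v)\ne0$. So $\pi(v)=[L(v)]$ defines a continuous extension, which maps $S^{N-1}$ onto the boundary $\partial$. Lemma \ref{crossing} and Proposition \ref{convex} now complete the proof of Theorem \ref{B}.

\emph{The fibers are cell-like.} Let $z\in\partial$. As $W$ ranges over the open neighborhoods of $z$, the sets $\pi^{-1}(W)$ form a neighborhood basis of $\pi^{-1}(z)$. Each is a manifold with boundary, and so is homotopy equivalent to its interior $W\cap\Hit(S,G)$. Hence whether $\pi^{-1}(z)$ is cell-like does not depend on $\gamma$. For a suitable $\gamma$ this fiber is contractible, by Theorem \ref{B}.

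\emph{The boundary has finite dimension.} Normalize $L(v)$ by the sum of $\varrho(L(v)(\delta))$ over a finite set of $\delta$ for which this sum never vanishes. This identifies $\partial$ with a compact subset of $\fa^\Gamma$. That set is the inverse limit of its projections to finitely many factors, which are semialgebraic of dimension at most $N-1$. So $\dim\partial\le N-1$.

\emph{Discs can be made disjoint.} In rank one the last assertion of the theorem is Thurston's, so assume $r\ge2$. Then $N-1\geq5$, and $\Xi$ maps $\R^N$ linearly onto a space $\R^q$ with $q\ge6$. Given two maps of the disc into $\partial$, choose smooth approximate lifts $f_1,f_2$ to $S^{N-1}$. Linearly dependent pairs have codimension $q-1>4$ in $\R^q\times\R^q$. After a small perturbation, $\Xi(f_1(p))$ and $\Xi(f_2(p'))$ are therefore independent for all $p,p'$. By Lemma \ref{pairing}, the maps $\pi f_1$ and $\pi f_2$ have disjoint images.

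By Theorem \ref{edwards}, $\partial$ is a sphere, and $\pi|_{S^{N-1}}$ is a uniform limit of homeomorphisms $\pi_n$. The homeomorphisms $\pi_{n+1}\pi_n^{-1}$ of $\partial$ tend to the identity. The homeomorphism group of a compact manifold is locally contractible \cite{EK71}, so for large $n$ we can join $\pi_n$ to $\pi_{n+1}$ by isotopies whose sizes tend to zero. This gives a continuous family of maps $\Pi_t:S^{N-1}\to\partial$, for $0\le t\le1$, which are homeomorphisms for $t<1$ and satisfy $\Pi_1=\pi|_{S^{N-1}}$.

Identify the radial compactification with the closed unit ball. The map $tv\mapsto(\Pi_t(v),t)$ sends it continuously onto the cone over $\partial$, and has exactly the same fibers as $\pi$. Hence $\cHit(S,G)$ is homeomorphic to this cone, which is a closed ball, and $\Hit(S,G)$ corresponds to its interior.
\end{proof}

\begin{thebibliography}{BIPP23}

\bibitem[BBO05]{BBO05} P.~Biane, P.~Bougerol and N.~O'Connell, \emph{Littelmann paths and Brownian paths}, Duke Math. J. 130 (2005).

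\bibitem[BD14]{BD14} F.~Bonahon and G.~Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. 163 (2014).

\bibitem[BIPP21]{BIPP21} M.~Burger, A.~Iozzi, A.~Parreau and M.~B.~Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem[BIPP22]{BIPP22} M.~Burger, A.~Iozzi, A.~Parreau and M.~B.~Pozzetti, \emph{Weyl chamber length compactification of the $\PSL(2,\R)\times\PSL(2,\R)$ maximal character variety}, arXiv:2112.13624.

\bibitem[BIPP23]{BIPP23} M.~Burger, A.~Iozzi, A.~Parreau and M.~B.~Pozzetti, \emph{The real spectrum compactification of character varieties}, arXiv:2311.01892.

\bibitem[Bon88]{Bon88} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[BZ97]{BZ97} A.~Berenstein and A.~Zelevinsky, \emph{Total positivity in Schubert varieties}, Comment. Math. Helv. 72 (1997).

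\bibitem[Dav86]{Dav86} R.~J.~Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[Edw16]{Edw16} R.~D.~Edwards, \emph{Approximating certain cell-like maps by homeomorphisms}, arXiv:1607.08270.

\bibitem[EK71]{EK71} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[EOT26]{EOT26} P.~Evans, C.~Ouyang and A.~Tamburelli, \emph{Compactifying the $G_2'$-Hitchin component via almost-complex curves}, arXiv preprint, November 2026.

\bibitem[FG06]{FG06} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[FG11]{FG11} V.~Fock and A.~Goncharov, \emph{Cluster $\mathcal X$-varieties at infinity}, arXiv:1104.0407.

\bibitem[FLP79]{FLP79} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

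\bibitem[FZ99]{FZ99} S.~Fomin and A.~Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999).

\bibitem[GS15]{GS15} A.~Goncharov and L.~Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. 202 (2015).

\bibitem[Gup26]{Gup26} S.~Gupta, \emph{Length-convexity and domination for Hitchin representations}, arXiv:2610.24606.

\bibitem[Hit92]{Hit92} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem[Lac77]{Lac77} R.~C.~Lacher, \emph{Cell-like mappings and their generalizations}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem[Le16]{Le16} I.~Le, \emph{Higher laminations and affine buildings}, Geom. Topol. 20 (2016).

\bibitem[LTW22]{LTW22} J.~Loftin, A.~Tamburelli and M.~Wolf, \emph{Limits of cubic differentials and buildings}, arXiv:2208.07532.

\bibitem[Lus94]{Lus94} G.~Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994.

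\bibitem[Ma26]{Ma26} W.~Ma, \emph{Holonomy asymptotics along quartic differential rays}, arXiv:2608.04729.

\bibitem[Mar16]{Mar16} B.~Martelli, \emph{An introduction to geometric topology}, arXiv:1610.02592.

\bibitem[MOT24]{MOT24} G.~Martone, C.~Ouyang and A.~Tamburelli, \emph{A closed ball compactification of a maximal component via cores of trees}, Algebr. Geom. Topol. 24 (2024).

\bibitem[MZ19]{MZ19} G.~Martone and T.~Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. 94 (2019).

\bibitem[OT21]{OT21} C.~Ouyang and A.~Tamburelli, \emph{Limits of Blaschke metrics}, Duke Math. J. 170 (2021).

\bibitem[OT23]{OT23} C.~Ouyang and A.~Tamburelli, \emph{Length spectrum compactification of the $\mathrm{SO}_0(2,3)$-Hitchin component}, Adv. Math. 420 (2023).

\bibitem[Ota90]{Ota90} J.-P.~Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

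\bibitem[Ota92]{Ota92} J.-P.~Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Par12]{Par12} A.~Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem[Rei25]{Rei25} C.~Reid, \emph{Boundary currents of Hitchin components}, arXiv:2504.12294.

\bibitem[Rei26]{Rei26} C.~Reid, \emph{Limits of convex projective surfaces and Finsler metrics}, J. Geom. Anal. 36 (2026).

\end{thebibliography}

\end{document}
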